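\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
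\newcommand{\cS}{\mathcal{S}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Base change to arbitrary number fields]{Base change of holomorphic modular forms to arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every holomorphic newform over $\Q$ has a base change to every number field, with no condition on the Galois group or the signature. In particular, every elliptic curve over $\Q$ is modular over every number field. We pass from totally real fields to all fields by means of the converse theorem and a Poisson summation formula for Jacquet--Rallis orbital integrals.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A$ be the ring of adeles of $\Q$, let $\pi=\otimes_\nu\pi_\nu$ be a cuspidal automorphic representation of $\GL_2(\A)$, and let $E$ be a number field. If $u$ is a place of $E$ above $\nu$, then restricting the Langlands parameter of $\pi_\nu$ to $E_u$ defines a representation $\BC_u(\pi_\nu)$ of $\GL_2(E_u)$. The purpose of a global converse theorem is to recognize when such a collection of local representations is automorphic, and base change is one of the oldest test cases. Langlands predicted the following.

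\begin{conj}[Base change for $\GL_2$]\label{conj}
There is an automorphic representation $\Pi_E$ of $\GL_2(\A_E)$ such that $\Pi_{E,u}\cong\BC_u(\pi_\nu)$ for every place $u$ of $E$.
\end{conj}

The quadratic case was treated with the converse theorem by Doi and Naganuma (\cite{DN69}) and by Jacquet (\cite{Jac72}). Langlands, following Saito and Shintani, proved the cyclic case (\cite{Lan80}). Jacquet, Piatetski-Shapiro and Shalika proved the non-normal cubic case (\cite{JPSS81}). For a holomorphic newform of weight at least $2$, Dieulefait proved Conjecture \ref{conj} for all totally real $E$ (\cite{Die12,Die15}). The corresponding statement in weight $1$ follows from the work of Pilloni and Stroh (\cite{PS16}). Recent work extends Dieulefait's theorem to certain other base fields, again for totally real extensions (\cite{BC26}).

These last results depend on modularity lifting theorems, which are essentially confined to totally real and CM fields. Getz has proposed an approach to non-solvable base change through the trace formula, but it is conditional (\cite{Get12}). As far as we know, for a newform of weight at least $2$ without complex multiplication, the conjecture was open for every field of degree $n\geq5$ with Galois group $S_n$ and a complex place. See \cite{Stu25} for an arithmetic problem in which this gap is the obstacle.

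In this paper we remove all conditions on $E$.

\begin{thm}[Base change for holomorphic newforms]\label{main}
Suppose that $\pi$ is generated by a holomorphic newform $f$ of weight $k\geq1$. Then Conjecture \ref{conj} holds for every number field $E$. If $k\geq2$ and $f$ does not have complex multiplication, then $\Pi_E$ is cuspidal.
\end{thm}

\begin{cor}\label{cor}
Let $A$ be an elliptic curve over $\Q$ and let $E$ be any number field.
\begin{enumerate}
\item $A$ is modular over $E$. The function $L(s,A/E)$ is entire and satisfies the expected functional equation.
\item For every Artin representation $\tau$ of $\mathrm{Gal}(\overline E/E)$, the function $L(s,A/E,\tau)$ has a meromorphic continuation and satisfies the expected functional equation. It is entire if $\tau$ is monomial.
\end{enumerate}
\end{cor}

Our argument starts from the totally real case, so it says nothing about Maass forms.

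We now describe the ideas of the proof. Write $\pi_E=\otimes_u\BC_u(\pi_\nu)$. By the converse theorem, the automorphy of $\pi_E$ amounts to a Voronoi summation formula over $E$. We consider these formulae for all algebras $E=\Q[\lambda]/(P)$ of a given degree $n$ at once. The Kirillov functions of the $\pi_E$ can be written as twisted orbital integrals on the Jacquet--Rallis space $\h\times V$. Here $V$ is a local Hermitian space of rank $n$, and $\h$ is its space of self-adjoint operators. Summing over all rational invariants gives a distribution $\Theta$. The space $\h\times V$ has two commuting partial Fourier transforms, $\cF_V$ and $\cF_\h$. Invariance of $\Theta$ under $\cF_V$ is the Voronoi formula in degree $n$, which is what we want to prove. Invariance under $\cF_\h$, on the other hand, involves only smaller degrees.

\begin{thm}[See Theorem \ref{poisson} for the precise statement]\label{poisson intro}
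Suppose that $\pi$ has a base change to all fields of degree less than $n$. Then $\Theta(\cF_\h\Phi)=\Theta(\Phi)$ for all test functions $\Phi$ which satisfy a genericity condition at the ramified primes.
\end{thm}

The transform $\cF_V$ preserves the characteristic polynomial $P$. The transform $\cF_\h$ does not, and over $\R$ it carries operators with real eigenvalues to operators with non-real eigenvalues. Hence the Voronoi formulae for totally real fields imply some Voronoi formulae for fields with a complex place. We show that they imply enough of them, and proceed by induction on the degree and the number of complex places.

Several ingredients come from earlier work. The orbital integrals are those of Jacquet and Rallis (\cite{JR11}), with a more general twisting character. The use of partial Fourier transforms and induction on $n$ in this setting is due to W.~Zhang (\cite{Zha14}). It was developed, by means of the Weil representation, in \cite{BP21} and \cite{Zha21}, where the goals were the fundamental lemma and its arithmetic analogue. Lemma \ref{block} is a variant of Harish-Chandra's limit formula. The removal of singular terms in \S\ref{weak} by additive translations is in the spirit of Booker's work (\cite{Boo03}). The starting point for this paper was Hazeltine's direct proof of a local converse theorem (\cite{Haz25}), in which Howe vectors are used to control supports. We use none of its results, but the test functions of \S\ref{bad primes} play a similar role.

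The paper is organized as follows. In \S\ref{groups}, we fix the representations and recall the converse theorem. In \S\ref{orbital}, we study the orbital integrals and outline the proof. In \S\ref{bad primes} and \S\ref{infinity}, we construct test functions at the ramified primes and at infinity. In \S\ref{proof}, we prove the summation formula and deduce Theorem \ref{main}.

\section{The groups and representations}\label{groups}

Fix $\pi$ as in Theorem \ref{main}, normalized to be unitary. Its local components are tempered. Let $\omega$ be its central character and put $N=k-1$. Fix a non-empty finite set $S$ of primes which contains the divisors of the level. Let $\psi$ be the standard character of $\A/\Q$. On an \'etale algebra we use the character $\psi\circ\tr$. Put
$$
\bt(a)=\begin{pmatrix}a&\\&1\end{pmatrix},\quad
\bn(b)=\begin{pmatrix}1&b\\&1\end{pmatrix},\quad
\bn^-(b)=\begin{pmatrix}1&\\b&1\end{pmatrix},\quad
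\w=\begin{pmatrix}&1\\-1&\end{pmatrix}.
$$
Generic representations of $\GL_2$ are realized in their Kirillov models. Thus a vector is a function $\kappa$, and $\bt(a)\kappa(y)=\kappa(ya)$. At Archimedean places we use smooth Fr\'echet representations of moderate growth and completed tensor products. Schwartz--Bruhat spaces are denoted by $\cS$.

\subsection{The representation $\sigma_E$}
Let $K_\infty=\C$, and let $K_p=\Q_p\times\Q_p$ for every prime $p$. A unitary character $\theta$ of $K_\nu^\times$ determines an irreducible representation $\pi(\theta)$ of $\GL_2(\Q_\nu)$. It is dihedral if $\nu=\infty$, and it is a principal series otherwise. We choose $\theta_\nu$ as follows.
\begin{itemize}
\item $\theta_\infty(x)=(x/|x|)^N$. Then $\pi(\theta_\infty)\cong\pi_\infty$.
\item If $p\notin S$, then $\theta_p$ is unramified and $\pi(\theta_p)\cong\pi_p$.
\item If $p\in S$, then $\theta_p=(\omega_p,1)$.
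\end{itemize}
For an \'etale $\Q_\nu$-algebra $\cA$, let $\theta_\cA=\theta_\nu\circ\Nm_{\cA\otimes K_\nu/K_\nu}$. Let $\sigma_\cA=\pi(\theta_\cA)$ be the local base change of $\pi(\theta_\nu)$, an irreducible representation of $\GL_2(\cA)$. For an \'etale $\Q$-algebra $E$, put $\sigma_E=\otimes_\nu\sigma_{E\otimes\Q_\nu}$. It has central character $\omega\circ\Nm_{E/\Q}$, and it agrees with $\pi_E$ away from $S$. Define functionals on $\sigma_E$ by
$$
\Lambda_E(\kappa)=\sum_{y\in E^\times}\kappa(y),\qquad D_E=\Lambda_E-\Lambda_E\circ\w .
$$
By the standard estimates for Whittaker functions, $\Lambda_E$ is continuous and $g\mapsto\Lambda_E(g\kappa)$ has moderate growth. The functional $\Lambda_E$ is invariant under the upper triangular subgroup $B(E)$. Hence $D_E$ is invariant under $\bt(E^\times)$.

We call a number field $E$ \emph{$d$-good} if there is an automorphic representation $\Pi_E$ of $\GL_2(\A_E)$ with the following properties.
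\begin{itemize}
\item It is cuspidal, or it is induced from two unitary Hecke characters.
\item It agrees with $\sigma_E$ at every place not above $S$.
\item Its conductor exponents at the places above $S$ are at most $d$.
\end{itemize}
Such a $\Pi_E$ is unique by strong multiplicity one (\cite{JS81}).

\begin{prop}\label{real}
Conjecture \ref{conj} holds for $\pi$ when $E$ is totally real. In particular, for each $n$ there is a $d$ such that all totally real fields of degree $n$ are $d$-good.
\end{prop}

\begin{proof}
If $k\geq2$, then \cite[Theorem 1.2]{Die15} gives a Hilbert newform over $E$ whose $\ell$-adic representations are the restrictions of those of $f$. Its local components are identified by local-global compatibility (\cite{Car86,Tay89}; see \cite{Ski09}).

If $k=1$, then the Artin representation of $f$ (\cite{DS74}) has totally odd restriction to $E$. This restriction is automorphic, by \cite{PS16} if it is irreducible and by class field theory otherwise. The local components match at all places by the argument of \cite[\S12]{JL70}.

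The last assertion holds because $\Q_p$ has finitely many extensions of degree at most $n$.
\end{proof}

\subsection{Voronoi summation and the converse theorem}
Let $p\in S$, and let $\cA=\prod_u\cA_u$ be an \'etale $\Q_p$-algebra, with rings of integers $\oo_u$. We say that $\kappa\in\sigma_\cA$ is \emph{$c$-deep} if
$$
\int_{1+p^c\oo_u}\kappa(ya)\,da=0\qquad\text{for all $y\in\cA^\times$ and all $u$.}
$$
We always take $c\geq1$ so large that $\omega_p$ is trivial on $1+p^c\mathbb Z_p$ for all $p\in S$.

\begin{lemma}\label{voronoi}
Given $n$ and $d$, there is a $c$ with the following property. Let $E$ be a product of $d$-good fields of degree at most $n$, and let $\kappa=\otimes_\nu\kappa_\nu\in\sigma_E$. If $\kappa_p$ is $c$-deep for every $p\in S$, then $D_E(\kappa)=0$.
\end{lemma}

\begin{proof}
We may assume that $E$ is a field. Let $u$ lie above $p\in S$. The Mellin transform of a $c$-deep function is supported on characters $\chi$ which are non-trivial on $1+p^c\oo_u$. Suppose that $c$ is large in terms of $n$ and $d$. Then the twists of $\Pi_{E,u}$ and $\sigma_{E,u}$ by such a $\chi$, and their duals, have trivial $L$-factors, and the two twists have the same $\varepsilon$-factor (\cite[Proposition 3.8]{JL70}; see \cite[\S\S23, 25]{BH06} for the explicit range). Hence the $c$-deep vectors in both Kirillov models are the compactly supported $c$-deep functions, and $\w$ acts on them in the same way.

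We may therefore regard $\kappa$ as a vector of $\Pi_E$. For the Hecke characters $\chi$ which occur in its Mellin transform, the completed function $L(s,\Pi_E\otimes\chi)$ is entire, bounded in vertical strips, and satisfies its functional equation. This is true even if $\Pi_E$ is not cuspidal, because $\chi$ is highly ramified above $S$. Mellin inversion gives $\Lambda_E(\kappa)=\Lambda_E(\w\kappa)$, as in \cite[\S11]{JL70}.
\end{proof}

The next lemma is the form of the converse theorem that we need. The argument is that of \cite{CPS94}.

\begin{lemma}\label{converse}
Let $E$ be a number field and let $0\neq\kappa_S\in\otimes_{p\in S}\sigma_{E_p}$. Suppose that, for each of two primes $q\notin S$, there is a non-zero $\kappa_q\in\sigma_{E_q}$ such that $D_E(\kappa_S\otimes\kappa_q\otimes\kappa')=0$ for all vectors $\kappa'$ in the component of $\sigma_E$ away from $S\cup\{q\}$. Then $E$ is $d$-good, where $d$ depends only on $\kappa_S$ and the algebras $E_p$ for $p\in S$.
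\end{lemma}

\begin{proof}
Put $S'=S\cup\{q\}$. Let $\Gamma\subseteq\GL_2(E_{S'})$ be a principal congruence subgroup which fixes $\kappa_S\otimes\kappa_q$. Every element of $\GL_2(E)\cap\Gamma$ is the product of a lower unipotent and an upper triangular element of $\GL_2(E)\cap\Gamma$. The first factor preserves $\Lambda_E\circ\w$ and the second preserves $\Lambda_E$. These two functionals agree on the space of vectors $\kappa=\kappa_S\otimes\kappa_q\otimes\kappa'$. So $\Lambda_E$ is invariant under $\GL_2(E)\cap\Gamma$ on this space.

By weak approximation, the function $g\mapsto\Lambda_E(g\kappa)$ on $\Gamma\times\GL_2(\A_E^{S'})$ extends uniquely to a left $\GL_2(E)$-invariant function on $\GL_2(\A_E)$. The extension has moderate growth and central character $\omega\circ\Nm_{E/\Q}$. It is non-zero as soon as $\kappa(y)\neq0$ for some $y\in E^\times$, which we can arrange. Take $\kappa'$ to be finite under the maximal compact subgroup. An irreducible quotient $\Pi$ of the module generated by this automorphic form agrees with $\sigma_E$ away from $S'$ and has a non-zero $\Gamma$-fixed vector.

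If $\Pi$ is not cuspidal, then it is a constituent of a representation induced from two Hecke characters (\cite[\S10]{JL70}). These characters are unitary, since $\sigma_E$ is tempered, so the induced representation is irreducible. The $\Gamma$-fixed vector bounds the conductor of $\Pi$ above $S$. By strong multiplicity one, the two choices of $q$ give the same $\Pi$. So $\Pi$ also agrees with $\sigma_E$ above $q$.
\end{proof}

\subsection{The Weil representation}
Fix a place $\nu$, and write $F=\Q_\nu$, $K=K_\nu$ and $\theta=\theta_\nu$. Let $(W,q)$ be a non-degenerate quadratic space over $F$, and put $(x,x')=q(x+x')-q(x)-q(x')$. Define
$$
\cF_W\varphi(x)=\gamma(\psi\circ q)\int_W\varphi(x')\psi((x,x'))\,dx',
$$
where the measure is self-dual and $\gamma(\psi\circ q)$ is the Weil index (\cite{Wei64}). This operator commutes with isometries, and $\cF_{W\oplus W'}=\cF_W\cF_{W'}$.

Let $\cA$ be an \'etale $F$-algebra. Let $L$ be a free $\cA\otimes K$-module of rank one, with a basis $\ell$ and a non-degenerate Hermitian form $h_\cA$. Let $T$ be its unitary group. We give $L$ the quadratic form $\tr_{\cA/F}h_\cA(v,v)$. For $\varphi\in\cS(L)$ and $y\in\cA^\times$, put
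$$
\kappa_\varphi(y)=|y|^{1/2}\theta_\cA(x)\int_T\varphi(\tau x\ell)\theta_\cA(\tau)\,d\tau\qquad\text{if }y=h_\cA(x\ell,x\ell).
$$
Put $\kappa_\varphi(y)=0$ if $y$ is not represented by $h_\cA$. The following is the construction of $\pi(\theta_\cA)$ from the Weil representation.

\begin{lemma}[{\cite[\S\S1, 3, 5, 6]{JL70}}]\label{weil}
The map $\varphi\mapsto\kappa_\varphi$ is a continuous map from $\cS(L)$ to $\sigma_\cA$, and $\kappa_{\cF_L\varphi}=\w\kappa_\varphi$. If $\nu$ is finite, then it is surjective, and for unramified data it takes the characteristic function of the standard lattice to a spherical vector. If $\nu=\infty$, then the $\bt(\cA^\times)$-translates of its image span a dense subspace.
\end{lemma}

\section{Orbital integrals and Fourier transforms}\label{orbital}

We keep the local notation. Let $(V,h)$ be a non-degenerate Hermitian space of rank $n$ over $K$. Let $G$ be its unitary group, let $\h$ be the space of self-adjoint endomorphisms of $V$, and put $\X=\h\times V$. The group $G$ acts on $\X$, and we write $gX$ for $gXg^{-1}$. The invariant quadratic forms $\frac12\tr X^2$ on $\h$ and $h(v,v)$ on $V$ give commuting operators $\cF_\h$ and $\cF_V$ on $\cS(\X)$. We fix a basis of $\bigwedge^nV$ and a Haar measure on $G$.

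If $\nu=p$, then $G=\GL_n(F)$ and $\X=\mathfrak{gl}_n(F)\times F^n\times F_n$, where $F^n$ and $F_n$ are the spaces of columns and rows. In this case we use the standard basis and the standard measure, and we let $\Phi^\circ$ be the characteristic function of the integral points. For odd $p$, it is fixed by $\cF_\h$ and $\cF_V$.

\subsection{Definition and estimates}
The invariant of $x=(X,v)\in\X$ is the pair of polynomials $a(x)=(P,Q)$ defined by
$$
P(\lambda)=\det(\lambda-X),\qquad Q(\lambda)/P(\lambda)=h((\lambda-X)^{-1}v,v).
$$
Put $\Delta(a)=\det\big(h(X^iv,X^jv)\big)_{0\leq i,j<n}$. Up to sign, this is the resultant of $P$ and $Q$. Let $Z_n$ be the variety of pairs $(P,Q)$ with $P$ monic of degree $n$, $\deg Q<n$ and $\Delta\neq0$.

We call $x$ \emph{regular} if $a(x)\in Z_n(F)$, that is, if the matrix $M(x)=(v,Xv,\dots,X^{n-1}v)$ is invertible. If $x$ and $x'$ are regular and have the same invariant, then
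\begin{equation}\label{transport}
g=M(x')M(x)^{-1}
\end{equation}
is the unique element of $G$ with $gx=x'$. Put $\Omega(x)=\theta(\det M(x))\,|\det M(x)|_K^{1/2}$. For $\Phi\in\cS(\X)$ and $a\in Z_n(F)$, define
$$
O(\Phi,a)=\int_G\Phi(gx)\Omega(gx)\,dg\qquad\text{if }a=a(x).
$$
Put $O(\Phi,a)=0$ if there is no such $x$. Note that $\Omega(gx)=\theta(\det g)\Omega(x)$, and that $|\Omega(x)|$ is a constant multiple of $|\Delta(a)|^{1/2}$.

\begin{lemma}\label{estimates}
\begin{enumerate}
\item[]
\item Let $\nu=p$. Then $O(\Phi,\cdot)$ has bounded support, and $|O(\Phi,a)|\leq C_\Phi|\Delta(a)|^{-n}$. For $\Phi=\Phi^\circ$, the support consists of integral points and we may take $C_\Phi=1$. If $p\notin S$, $a$ is integral and $\Delta(a)$ is a unit, then $O(\Phi^\circ,a)=1$.
\item Let $\nu=\infty$. For every $m$ there is a Schwartz seminorm $\|\cdot\|_m$ such that
$$|O(\Phi,a)|\leq\|\Phi\|_m(1+\|a\|)^{-m}(1+|\Delta(a)|^{-C}),$$
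where $C$ depends only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $v=(v_1,v_2)$ and let $a$ be integral. The integral $\int_G\Phi^\circ(gx)\,dg$ counts the $X$-stable lattices which lie between the span of the $X^iv_1$ and the dual of the span of the $v_2X^i$. The index of the first lattice in the second is $|\Delta(a)|^{-1}$. So there are at most $|\Delta(a)|^{-n}$ intermediate lattices, and there is exactly one if $\Delta(a)$ is a unit. A general $\Phi$ is dominated by a multiple of a dilate of $\Phi^\circ$.

For (2), let $R\geq 2$ and consider the part of the orbit which lies in the ball of radius $R$. It is empty unless $\|a\|\ll R^{C}$. By \eqref{transport}, any two of its points differ by an element $g$ with $\|g\|\ll R^{C}|\Delta(a)|^{-1/2}$. Balls in $G$ have polynomial volume growth. The estimate follows by summing over dyadic $R$.
\end{proof}

\subsection{Kirillov functions}
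Let $\cA$ be an \'etale $F$-algebra of degree $n$. Let $z$ be a generator of $\cA$, with characteristic polynomial $P$. For $y\in\cA^\times$, define $a(z,y)=(P,Q)$ by $Q/P=\tr_{\cA/F}(y/(\lambda-z))$. This is a bijection from $\cA^\times$ to the fiber of $Z_n(F)$ over $P$. Put
$$
\kappa(\Phi,z)(y)=O(\Phi,a(z,y)).
$$

Suppose that $X\in\h$ has characteristic polynomial $P$. Letting $z$ act as $X$ makes $V$ a free $\cA\otimes K$-module of rank one. It has a unique Hermitian form $h_\cA$ with $\tr h_\cA=h$. Its unitary group $T$ is the centralizer of $X$ in $G$, and $a(X,v)=a(z,h_\cA(v,v))$. Moreover,
$$\Omega(X,x\ell)=\Omega(X,\ell)\,\theta_\cA(x)\,|x|_{\cA\otimes K}^{1/2}.$$
Integrating first over $T$, we obtain
\begin{equation}\label{fiber}
\kappa(\Phi,z)=\sum_Xc_X\int_{G/T}\kappa_{\Phi(gX,\,g\,\cdot\,)}\,\theta(\det g)\,dg .
\end{equation}
Here $X$ runs over representatives of the finitely many orbits with characteristic polynomial $P$, and $c_X$ is a non-zero constant which varies continuously with $z$.

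If $\nu$ is finite, then the integrand has compact support, locally uniformly in $z$, because the orbit of $X$ is closed. If $\nu=\infty$, then the spectral projectors of a point $Y$ in the orbit are polynomials in $Y$. Using them to choose normalized eigenvectors, we can write
\begin{equation}\label{norm}
Y=gX\quad\text{with}\quad\|g\|\ll(1+\|X\|+\|Y\|)^C.
\end{equation}
The implied constant depends only on a lower bound for the distances between the eigenvalues. So in both cases \eqref{fiber} converges as an integral with values in $\sigma_\cA$.

\begin{lemma}\label{kirillov}
\begin{enumerate}
\item[]
\item We have $\kappa(\Phi,z)\in\sigma_\cA$ and $\kappa(\cF_V\Phi,z)=\w\kappa(\Phi,z)$. This vector is continuous in $\Phi$ and in $z$. If $\nu$ is finite, then it is locally constant in $z$.
\item For $X$ as above, every vector $\kappa_\varphi$ with $\varphi\in\cS(V)$ has the form $\kappa(\Phi,z)$. In particular, $\Phi\mapsto\kappa(\Phi,z)$ is surjective if $\nu$ is finite.
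\item If $p\notin S$ and $P$ is integral with unit discriminant, then $\kappa(\Phi^\circ,z)$ is the spherical vector whose value at $1$ is $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{fiber} and Lemma \ref{weil}, because $\cF_V$ commutes with $G$.

For (2), choose a local section of $G\to G/T$. The points $gX'$, with $g$ in this section and $X'\in F[X]$ close to $X$, form a neighborhood of $X$ in $\h$. Take $\Phi(gX',gv)=\beta(g,X')\varphi(v)$ for a suitable cutoff function $\beta$.

In the situation of (3), every $X$-stable lattice is a fractional ideal of $\cA$. So the integrand in \eqref{fiber} is supported on one orbit of $\GL_n(\mathbb Z_p)$, and the integral is spherical by Lemma \ref{weil}. Its value at $1$ is given by Lemma \ref{estimates}(1).
\end{proof}

\subsection{Descent}
Let $n\geq1$ and $e\in F^\times$, and suppose that $h(v_e,v_e)=e$. Let $V^\flat=v_e^\perp$, with the Hermitian form $h^\flat=h/e$. We attach a $\flat$ to all objects associated with $V^\flat$. For $X\in\h$, write $Xv_e=bv_e+v^\flat$, and let $X^\flat\in\h^\flat$ be the compression of $X$ to $V^\flat$. Then $X\mapsto(X^\flat,v^\flat,b)$ identifies $\h$ with $\X^\flat\times F$, and
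$$
\tfrac12\tr X^2=\tfrac12\tr(X^\flat)^2+h^\flat(v^\flat,v^\flat)+\tfrac12b^2.
$$
This gives the identity on which the paper rests:
\begin{equation}\label{factor}
\cF_\h=\cF_{\h^\flat}\,\cF_{V^\flat}\,\cF_F .
\end{equation}

By the Schur complement formula, the invariants $a=a(X,v_e)$ and $a^\flat=a(X^\flat,v^\flat)=(P^\flat,Q^\flat)$ are related by
\begin{equation}\label{euclid}
P=(\lambda-b)P^\flat-Q^\flat,\qquad Q=eP^\flat .
\end{equation}
Thus $a\mapsto(e,b,a^\flat)$ is an isomorphism from the part of $Z_n$ where $\deg Q=n-1$ onto $\mathbb G_m\times\mathbb G_a\times Z_{n-1}$. We also have
$$
v_e\wedge Xv_e\wedge\dots\wedge X^{n-1}v_e=v_e\wedge v^\flat\wedge X^\flat v^\flat\wedge\dots\wedge(X^\flat)^{n-2}v^\flat .
$$
So $\Omega(X,v_e)$ is a constant multiple of $\Omega^\flat(X^\flat,v^\flat)$.

For each $v$ with $h(v,v)=e$, choose $g_v\in G$ with $g_vv_e=v$. We require $g_v$ to be measurable in $v$, bounded on compact sets, and of polynomial growth if $\nu=\infty$. A \emph{descent} of $\Phi$ at $e$ is a function
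$$
\Phi_e(X)=c_e\int_{h(v,v)=e}\Phi(g_vX,v)\,\theta(\det g_v)\,dv ,
$$
where $dv$ is an invariant measure and $c_e\neq0$ is the constant for which the next lemma holds.

\begin{lemma}\label{descent}
We have $\Phi_e\in\cS(\h)$ and $O(\Phi,a)=O^\flat(\Phi_e(\cdot,b),a^\flat)$. The function $\cF_\h\Phi_e$ is a descent of $\cF_\h\Phi$. If $p\notin S$ and $e$ is a unit, then the characteristic function of $\mathfrak{gl}_n(\mathbb Z_p)$ is a descent of $\Phi^\circ$.
\end{lemma}

\begin{proof}
The growth condition on $g_v$ shows that $\Phi_e$ is a Schwartz function. By Witt's theorem, the quadric $h(v,v)=e$ is $G/G^\flat$. The formula for $O(\Phi,a)$ follows by integrating first over $G^\flat$. The second assertion holds because each $g_v$ is an isometry of $\h$. The third holds because $\GL_n(\mathbb Z_p)$ acts transitively on the integral points of the quadric.
\end{proof}

If $h$ does not represent $e$, then the corresponding orbital integrals vanish, and we put $\Phi_e=0$.

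\subsection{Outline of the proof of Theorem \ref{main}}
Let $\Theta(\Phi)$ be the sum of the adelic orbital integrals of $\Phi$ over $Z_n(\Q)$. By Lemma \ref{kirillov}, $\Theta(\Phi)-\Theta(\cF_V\Phi)$ is a sum of values of the functionals $D_E$ with $E$ of degree $n$. By Lemma \ref{descent} and \eqref{factor}, the invariance of $\Theta$ under $\cF_\h$ follows from three facts: its invariance under $\cF_{V^\flat}$ in rank $n-1$, its invariance under $\cF_{\h^\flat}$ in rank $n-1$, and Poisson summation in $b$.

Two local problems remain. At the primes in $S$, we need test functions for which every step of this induction involves only separable polynomials and deep vectors. At infinity, we need to know that Fourier transforms of functions supported on fewer non-real eigenvalues give enough vectors. These problems are solved in the next two sections.

\section{Test functions at the ramified primes}\label{bad primes}

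In this section, $F=\Q_p$ with $p\in S$, and $c$ is fixed. We define two subsets $\cD(V)$ and $\cP(V)$ of $\cS(\X)$. If $n=0$, then both are $\cS(\X)=\C$. Let $n\geq1$.
\begin{itemize}
\item $\Phi\in\cD(V)$ if $X$ has separable characteristic polynomial for all $(X,v)$ in the support of $\Phi$, and every vector $\kappa(\Phi,z)$ is $c$-deep.
\item $\Phi\in\cP(V)$ if $h(v,v)\neq0$ on the support of $\Phi$, and for each $e\in F^\times$ there is a descent $\Phi_e$ such that
$$\Phi_e(\cdot,b)\in\cD(V^\flat)\quad\text{and}\quad\cF_{V^\flat}\Phi_e(\cdot,b)\in\cP(V^\flat)\quad\text{for all }b\in F.$$
\end{itemize}
We call $X$ \emph{separable} if its characteristic polynomial is separable.

\begin{prop}\label{test}
Let $\cA$ be an \'etale $F$-algebra of degree $n$. There are $\Phi\in\cD(V)\cap\cP(V)$ and a generator $z$ of $\cA$ such that $\cF_V\Phi\in\cP(V)$ and $\kappa(\cF_\h\Phi,z)\neq0$.
\end{prop}

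We shall take $\Phi$ to be a wave packet far from the origin.

\subsection{Concentration}
Let $t$ run through an infinite set of negative powers of $p$, so that $|t|\to\infty$. Let $\eta=(X,v;Y,v')\in\X\times\X$. We say that a family $\Phi_t\in\cS(\X)$ \emph{concentrates at $\eta$} if the sets
$$
t^{-1}\operatorname{supp}\Phi_t\qquad\text{and}\qquad t^{-1}\operatorname{supp}\cF_\h\cF_V\Phi_t
$$
eventually lie in any given neighborhoods of $(X,v)$ and $(Y,v')$, respectively. The second condition is equivalent to two separate conditions, one on the $\h$-support of $\cF_\h\Phi_t$ and one on the $V$-support of $\cF_V\Phi_t$. It follows that $\cF_V\Phi_t$ and $\cF_\h\Phi_t$ concentrate at
$$
r_V\eta=(X,v';Y,-v)\qquad\text{and}\qquad r_\h\eta=(Y,v;-X,v'),
$$
respectively. The same definition makes sense on any quadratic space. Concentration is preserved when we fix the value of the variable in an orthogonal summand, apply isometries which tend uniformly to $1$, or integrate families which concentrate uniformly.

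If $h(v,v)\neq0$, decompose $X$ and $Y$ along $v$ as $(X^\flat,v^\flat,b)$ and $(Y^\flat,v'^\flat,b')$. Put $\eta^\flat=(X^\flat,v^\flat;Y^\flat,v'^\flat)$. We make the following definitions, which impose no condition when $n=0$.
\begin{itemize}
\item $\eta$ is \emph{$\cD$-generic} if $X$ is separable and $\det\big((X^{i+j}v,v')\big)_{0\leq i,j<n}\neq0$.
\item $\eta$ is \emph{$\cP$-generic} if $h(v,v)\neq0$, $\eta^\flat$ is $\cD$-generic, and $r_{V^\flat}\eta^\flat$ is $\cP$-generic.
\end{itemize}
Both conditions are Zariski open, and they make sense over $\overline F$.

\begin{lemma}\label{concentration}
Suppose that $\Phi_t$ concentrates at $\eta$, and let $|t|$ be sufficiently large. If $\eta$ is $\cD$-generic, then $\Phi_t\in\cD(V)$. If $\eta$ is $\cP$-generic, then $\Phi_t\in\cP(V)$.
\end{lemma}

\begin{proof}
Suppose that $\eta$ is $\cD$-generic, and put $\cA=F[X]=\prod_u\cA_u$. Let $(X_1,v_1)$ be in the support of $\Phi_t$. Since $X_1/t$ is close to $X$, it is separable, and $F[X_1]$ is the image of an embedding $\iota:\cA\to\mathrm{End}(V)$ close to the inclusion. Put $U=1+p^c\oo_u$. For $\alpha\in U$, replacing $v_1$ by $\iota(\alpha)v_1$ does not change $\Omega$, and it multiplies the Kirillov variable by $\alpha^2$. If a function has zero averages over the squares in $U$, then it has zero averages over $U$. So it suffices to prove that
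\begin{equation}\label{average}
\int_U\Phi_t(X_1,\iota(\alpha)v_1)\,d\alpha=0 .
\end{equation}
By Fourier inversion, $\Phi_t(X_1,\cdot)$ is a superposition of characters $\psi(-(\cdot,v_1'))$ with $v_1'/t$ close to $v'$. The linear form $\alpha\mapsto(\iota(\alpha)v_1,v_1')$ on $\cA_u$ is $t^2$ times a form close to $\alpha\mapsto(\alpha v,v')$. The latter is non-zero by genericity. For large $|t|$, we therefore obtain non-trivial characters of $p^c\oo_u$, and \eqref{average} follows.

We prove the second assertion by induction on $n$. Clearly $h(v_1,v_1)\neq0$ on the support of $\Phi_t$. We may take $\Phi_{t,e}=0$ unless $e$ is a value of $h$ on the support, in which case $e/t^2$ is close to $h(v,v)$. For these $e$, choose $v_e=sv$ with $s\in K^\times$ and $s/t$ close to $1$. Choose the elements $g_{v_1}$ in the definition of the descent so that they tend to $1$ uniformly on the support. Division by $s$ identifies $V^\flat$, and the decomposition of $\h$, with those attached to $v$. Hence, for any choice of $(e_t,b_t)$, the family $\Phi_{t,e_t}(\cdot,b_t)$ concentrates at $\eta^\flat$. By the first assertion and induction, for large $|t|$ it lies in $\cD(V^\flat)$ and its image under $\cF_{V^\flat}$ lies in $\cP(V^\flat)$. Since $(e_t,b_t)$ was arbitrary, this holds for all $(e,b)$ simultaneously once $|t|$ is large.
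\end{proof}

\subsection{The moment map}
Let $\cN$ be the variety of points $\eta=(x;\xi)\in\X\times\X$ such that $(Ax,\xi)=0$ for all $A\in\mathrm{Lie}(G)$. In terms of columns and rows, its equation is
\begin{equation}\label{moment}
[X,Y]+v_1v_2'-v_1'v_2=0 .
\end{equation}
It is stable under $r_V$ and $r_\h$.

\begin{lemma}\label{generic}
Let $\cA$ be an \'etale $F$-algebra of degree $n$. There is a point $\eta=(X,v;Y,v')\in\cN(F)$ such that $\eta$ is $\cD$-generic, $\eta$ and $r_V\eta$ are $\cP$-generic, $(Y,v)$ is regular, and $F[Y]\cong\cA$.
\end{lemma}

\begin{proof}
We first work over $\overline F$. Suppose that $X$ is diagonal with distinct entries. The diagonal entries of \eqref{moment} define a product of $n$ irreducible quadrics in the variables $(v,v')$. The other entries determine the off-diagonal part of $Y$. So the locus in $\cN$ where $X$ is separable is irreducible. Let $\cN^\circ$ be its open subset where $Y$ is also separable. It is stable under $r_V$. Take $X=Y$ diagonal, and take $v=v'$ with all coordinates equal to $1$. This point of $\cN^\circ$ is $\cD$-generic, and $(Y,v)$ is regular.

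We claim that $\cN^\circ$ contains a $\cP$-generic point. By induction and irreducibility, there is a $\cD$-generic point $\eta^\flat\in(\cN^\flat)^\circ$ such that $r_{V^\flat}\eta^\flat$ is $\cP$-generic. Complete it to a triple $(X,v,Y)$ by choosing $b$ and $b'$. For general $b$ and $b'$, both $X$ and $Y$ are separable, by \eqref{euclid}. The linear form $A\mapsto([A,X],Y)$ vanishes on the stabilizer $\mathrm{Lie}(G^\flat)$ of $v$, because $\eta^\flat\in\cN^\flat$. So it equals $A\mapsto-(Av,v')$ for some $v'$. This proves the claim.

Thus all the required conditions, except for $F[Y]\cong\cA$, hold on a dense open subset of $\cN^\circ$. Consider the part of $\cN$ where $(Y,v)$ is regular and $Y$ is separable. Since $G$ acts freely on the regular elements, this part is a vector bundle over a Zariski open subset of $\X$. It meets $\cN^\circ$, so the same conditions hold on a dense open subset of it. Finally, the condition $F[Y]\cong\cA$ is non-empty and open in the $p$-adic topology. The $F$-points of the bundle which satisfy it are therefore Zariski dense.
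\end{proof}

\begin{proof}[Proof of Proposition \ref{test}]
Choose $\eta$ as in Lemma \ref{generic}, and write $r_\h\eta=(x;\xi)$, so that $x=(Y,v)$. For a lattice $L\subseteq\X$, define $\Phi_t$ by
$$
\cF_\h\Phi_t(x_1)=\psi(-t(x_1,\xi))\,1_L(x_1-tx).
$$
The family $\cF_\h\Phi_t$ concentrates at $r_\h\eta$, so $\Phi_t$ concentrates at $\eta$. By Lemma \ref{concentration}, for large $|t|$ we have $\Phi_t\in\cD(V)\cap\cP(V)$ and $\cF_V\Phi_t\in\cP(V)$. Moreover,
$$
O(\cF_\h\Phi_t,a(tx))=\Omega(tx)\int_{t(gx-x)\in L}\psi(-t^2(gx,\xi))\,\theta(\det g)\,dg .
$$
By \eqref{transport}, every $g$ in the domain of integration has the form $\exp(A/t)$, where $A$ lies in a bounded set which shrinks to $0$ with $L$. Since $(Ax,\xi)=0$, we have
$$t^2(gx-x,\xi)=\tfrac12(A(Ax),\xi)+O(|t|^{-1}).$$
So the integrand is constant if $L$ is small and $|t|$ is large, and the integral is non-zero. Take $z$ to be the generator of $\cA\cong F[Y]$ corresponding to $tY$.
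\end{proof}

\section{Test functions at infinity}\label{infinity}

Let $\cA=\C^r\times\R^{n-2r}$ with $r\geq1$, and write $\cA=\C\times\cA_2$. Let $V=\cA\otimes_\R\C$, with the Hermitian form $\tr(v\overline{v'})$, where the bar acts on the second factor. Its signature is $(n-r,r)$. We have a corresponding decomposition $V=V_1\oplus V_2$, and $V_1$ has signature $(1,1)$.

Every $z\in\cA$ acts on $V$ as an element of $\h$. For any element of $\h$, the generalized eigenspaces for the eigenvalues in the upper half plane span an isotropic subspace. Hence an element of $\h$ has at most $r$ pairs of non-real eigenvalues. If $z$ is a generator, then all its real eigenlines must be positive. So in this case there is only one orbit in \eqref{fiber}, and we may take $X=z$.

Let $U\subseteq\h$ be the interior of the set of elements with fewer than $r$ pairs of non-real eigenvalues. Let $\cC$ be the space of $\Phi\in\cS(\X)$ whose support projects into a compact subset of $U$. It is stable under $\cF_V$. Define $U_1$ and $\cC_1$ in the same way for $V_1$. Thus $U_1$ consists of the operators with two distinct real eigenvalues.

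We also need a model for $\sigma_\C$. Let $|\cdot|$ be the usual absolute value on $\C$, and let $I$ be the representation of $\GL_2(\C)$ unitarily induced from $(|\cdot|^{-N},|\cdot|^N)$. It is a space of smooth sections of a line bundle on $B\backslash\GL_2=\PP^1(\C)$. We use the coordinate $\zeta$ for the coset of $\w\bn(\zeta)$, so that the identity coset is $\infty$. In this coordinate,
$$
\bn(b)\phi(\zeta)=\phi(\zeta+b),\qquad\w\phi(\zeta)=|\zeta|^{2N-2}\phi(-1/\zeta).
$$
The representation $\sigma_\C$ is the principal series attached to the characters $(x/|x|)^{\pm N}$. By \cite[Theorem 6.2]{JL70}, it is the generic quotient of $I$. The quotient map $j:I\to\sigma_\C$ is the Jacquet integral, and so
\begin{equation}\label{jacquet}
j\phi(y)=|y|^{N+1}\widehat\phi(y)\qquad\text{for }\phi\in\cS(\C)\subseteq I .
\end{equation}

\begin{prop}\label{arch}
Let $\cK\subseteq\sigma_\cA$ be a closed subspace which is stable under $\bt(\cA^\times)$. Suppose that it contains $\kappa(\cF_\h\Phi,z)$ for all $\Phi\in\cC$ and all generators $z$ of $\cA$. Let $\delta$ be a continuous functional which vanishes on $\cK$, and let $\kappa_2\in\sigma_{\cA_2}$. Then the distribution $\phi\mapsto\delta(j\phi\otimes\kappa_2)$ on $\PP^1(\C)$ is supported on $\{0,\infty\}$.
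\end{prop}

We first reduce to $n=2$, and then treat that case by a direct computation.

\begin{lemma}\label{block}
The space $\cK$ contains $\kappa(\cF_{\h_1}\Phi_1,i)\otimes\kappa_2$ for all $\Phi_1\in\cC_1$ and all $\kappa_2\in\sigma_{\cA_2}$.
\end{lemma}

\begin{proof}
We may assume that $n>2$. Fix a generator $z=(i,z_2)$ of $\cA$, and put $J=(1,0)\in\cA$. Let $H$ be the product of the unitary groups of $V_1$ and $V_2$. Let $\Phi\in\cC$, and let $s$ be a large real number. Then $z+sJ$ is a generator, and $\Phi(X,v)\psi(-s\tr JX)$ belongs to $\cC$. By \eqref{fiber},
\begin{equation}\label{limit}
s^{\dim G/H}\int_{G/T}\kappa_{\cF_\h\Phi(g(z+sJ)-sJ,\,g\,\cdot\,)}\,\theta(\det g)\,dg\in\cK .
\end{equation}
We let $s\to\infty$. Put $R=\|g(z+sJ)-sJ\|$. By \eqref{norm} and the rapid decay of $\cF_\h\Phi$, the region $R>s^{1/2}$ contributes $O(s^{-m})$ for every $m$, in every continuous seminorm.

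Suppose that $R\leq s^{1/2}$. The spectral projector of $g(z+sJ)$ for the eigenvalues $s\pm i$ is $gJ$, and perturbation theory gives $gJ=J+O(R/s)$. So $g=\exp(A/s)g_0$, where $g_0\in H$, $A$ is block off-diagonal, and $\|A\|\ll R$. We then have
$$
g(z+sJ)-sJ=g_0z+[A,J]+O\big(s^{-1}\|A\|(\|A\|+\|g_0z\|)\big).
$$
In particular, $\|A\|+\|g_0z\|\ll1+R$. By \eqref{norm} for $H$, the integrand in this region is $O((1+\|A\|+\|g_0z\|)^{-m})$ for every $m$, uniformly in $s$. The power of $s$ in \eqref{limit} cancels the Jacobian of $A\mapsto A/s$. So we may pass to the limit under the integral sign.

The map $A\mapsto[A,J]$ is an isomorphism onto the orthogonal complement of $\h_1\times\h_2$ in $\h$. Integrating $\cF_\h\Phi$ over this complement gives a non-zero multiple of $\cF_{\h_1\times\h_2}\Phi^H$, where $\Phi^H$ is the restriction of $\Phi$ to $\h_1\times\h_2\times V$. Hence
\begin{equation}\label{levi}
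\int_{H/T}\kappa_{\cF_{\h_1\times\h_2}\Phi^H(g_0z,\,g_0\,\cdot\,)}\,\theta(\det g_0)\,dg_0\in\cK .
\end{equation}

Now let $\Phi_1\in\cC_1$ and $\Phi_2\in C_c^\infty(\h_2\times V_2)$. Put $\Phi^H=\Phi_1(X_1-t,v_1)\Phi_2(X_2,v_2)$, with $t$ real and large. On its support, $X_1$ has distinct real eigenvalues, none of which is an eigenvalue of $X_2$. Every nearby element of $\h$ therefore preserves a plane of signature $(1,1)$, on which it has real eigenvalues. The orthogonal complement of this plane has negative index $r-1$. So $(X_1,X_2)\in U$, and $\Phi^H$ is the restriction of an element of $\cC$.

The translation by $t$ multiplies the Fourier transform by a function of the trace, which is constant on the orbit of $i$. Thus \eqref{levi} is a non-zero multiple of
$$\kappa(\cF_{\h_1}\Phi_1,i)\otimes\kappa(\cF_{\h_2}\Phi_2,z_2).$$
The functions $\cF_{\h_2}\Phi_2$ are dense in the Schwartz space. By Lemmas \ref{kirillov} and \ref{weil}, the $\bt(\cA_2^\times)$-translates of the second factors span a dense subspace of $\sigma_{\cA_2}$. The lemma follows.
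\end{proof}

Let $\cK_0\subseteq\sigma_\C$ be the closed span of the $\bt(\C^\times)$-translates of the vectors $\kappa(\cF_{\h_1}\Phi_1,i)$, where $\Phi_1\in\cC_1$. It is stable under $\w$, by Lemma \ref{kirillov}(1).

\begin{lemma}\label{rank two}
The space $\cK_0$ contains the function
$$
y\longmapsto|y|^{N+1}\chi(\re y)\,\varphi(\im y/\re y)
$$
whenever $\chi\in C_c^\infty(\R_{>0})$ and $\widehat\varphi\in C_c^\infty(\R\setminus\{0\})$.
\end{lemma}

\begin{proof}
We use descent in $V_1$ at $e>0$. Taking $v_e=\sqrt e\,v_1$, we obtain a decomposition of $\h_1$ which is independent of $e$. The space $V^\flat$ is a negative line, so we may identify it with $\C$ in such a way that $h^\flat(v^\flat,v^\flat)=-|v^\flat|^2$. By \eqref{euclid}, the element $(X^\flat,v^\flat,b)\in\R\times\C\times\R$ lies in $U_1$ if and only if $|X^\flat-b|>2|v^\flat|$.

Let $\Psi\in C_c^\infty(U_1)$ and $\chi_0\in C_c^\infty(\R_{>0})$. Using a smooth local section $v\mapsto g_v$ and a cutoff function, we can find $\Phi_1\in\cC_1$ whose descent at $e$ is $\chi_0(e)\Psi$ for $e>0$, and is zero for $e<0$. Choose $\Psi$ so that
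$$
\cF_{\h_1}\Psi(X^\flat,v^\flat,b)=\varphi_0(X^\flat,b)\,\overline{v^\flat}^{\,N}\beta(\epsilon|v^\flat|).
$$
Here $\varphi_0$ is the Fourier transform of a smooth function with compact support disjoint from the diagonal of $\R^2$. The function $\beta(|\cdot|)$ is the Fourier transform of a radial function in $C_c^\infty(\C)$, with $\beta(0)=1$. For small $\epsilon>0$, the function $\Psi$ is indeed supported in $U_1$.

Put $\rho=\im y/\re y$. The invariant $a(i,y)$ has $P=\lambda^2+1$. By \eqref{euclid}, it corresponds to
$$
e=2\re y,\qquad b=-\rho,\qquad X^\flat=\rho,\qquad|v^\flat|^2=1+\rho^2=|y|^2/(\re y)^2.
$$
In rank one, the orbital integral of $\overline{v^\flat}^{\,N}$ is a constant multiple of $|v^\flat|^{N+1}$. So Lemma \ref{descent} gives
$$
\kappa(\cF_{\h_1}\Phi_1,i)(y)=|y|^{N+1}\chi(\re y)\,\varphi_0(\rho,-\rho)\,\beta\big(\epsilon\sqrt{1+\rho^2}\big).
$$
As $\chi_0$ varies, $\chi$ is an arbitrary element of $C_c^\infty(\R_{>0})$. As $\varphi_0$ varies, $\rho\mapsto\varphi_0(\rho,-\rho)$ is an arbitrary function with Fourier transform in $C_c^\infty(\R\setminus\{0\})$. Let $\epsilon\to0$. After division by $|y|^{N+1}$, the right side converges in $\cS(\C)$. By \eqref{jacquet}, it converges in $\sigma_\C$.
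\end{proof}

\begin{proof}[Proof of Proposition \ref{arch}]
By Lemma \ref{block}, it suffices to show that $\delta\circ j$ is supported on $\{0,\infty\}$ whenever $\delta$ is a continuous functional on $\sigma_\C$ which vanishes on $\cK_0$. Define a tempered distribution $\mu$ on $\C$ by $\mu(g)=\delta(|y|^{N+1}g)$.

Fix $\chi\in C_c^\infty(\R_{>0})$. By Lemma \ref{rank two}, the distribution
$$\varphi\longmapsto\mu\big(\chi(\re y)\varphi(\im y/\re y)\big)$$
on $\R$ has Fourier transform supported at $0$. So it is a polynomial. Its degree is less than an integer $m$ which depends only on the order of $\mu$ as a tempered distribution. Hence $(\partial/\partial\im y)^m\mu=0$ on the half plane $\re y>0$.

The same argument applies to every rotation of $\mu$. So near any point $y\neq0$, the $m$-th directional derivatives of $\mu$ vanish for an open set of directions. Then all derivatives of order $m$ vanish, and $\mu$ is the sum of a polynomial and a distribution supported at $0$. By \eqref{jacquet}, the restriction of $\delta\circ j$ to $\C$ is the Fourier transform of $\mu$, so it has the same form. In particular, it is given on $\C^\times$ by a polynomial $\Pi(\zeta)$ in $\zeta$ and $\overline\zeta$.

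Since $\cK_0$ is stable under $\w$, the same conclusion holds for $\delta\circ\w$. Thus $|\zeta|^{-2N-2}\Pi(-1/\zeta)$ is also a polynomial. It tends to $0$ at infinity, so it vanishes. Hence $\delta\circ j$ vanishes on $\C^\times$.
\end{proof}

\section{Proof of the base change theorem}\label{proof}

\subsection{The summation formula}
Let $V_\infty$ be any Hermitian space of rank $n$ over $\C$, and let $V_p$ be the split space of rank $n$ for every $p$. These spaces are not required to come from a global space. Let $\Phi=\otimes_\nu\Phi_\nu$, with $\Phi_p=\Phi^\circ$ for almost all $p$. Define
$$
\Theta(\Phi)=\sum_{a\in Z_n(\Q)}\ \prod_\nu O(\Phi_\nu,a).
$$
For $n=0$, we put $\Theta(\Phi)=\Phi\in\C$.

By Lemma \ref{estimates}(1), only those $a$ with bounded denominators contribute. For such $a$, the number $|\Delta(a)|_\infty$ is bounded below, and the product over the finite places is $O(|\Delta(a)|_\infty^n)$. So Lemma \ref{estimates}(2) shows that the series converges absolutely and is a tempered distribution in $\Phi_\infty$.

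Let $P\in\Q[\lambda]$ be monic and separable of degree $n$. Put $E=\Q[\lambda]/(P)$, and let $z$ be the class of $\lambda$. By Lemma \ref{kirillov}, $\kappa(\Phi,z)=\otimes_\nu\kappa(\Phi_\nu,z)$ is a vector of $\sigma_E$. Moreover,
\begin{equation}\label{contribution}
\text{the contribution of $P$ to $\Theta(\Phi)-\Theta(\cF_V\Phi)$ is }D_E(\kappa(\Phi,z)).
\end{equation}

\begin{thm}\label{poisson}
Suppose that all number fields of degree less than $n$ are $d$-good. Let $c$ be at least as large as the constant attached to $n$ and $d$ in Lemma \ref{voronoi}. If $\Phi_p\in\cP(V_p)$ for every $p\in S$, then $\Theta(\cF_\h\Phi)=\Theta(\Phi)$.
\end{thm}

\begin{proof}
We argue by induction on $n$, with $c$ fixed. The case $n=0$ is trivial. For $p\in S$, we have $h(v,v)\neq0$ on the supports of $\Phi_p$ and $\cF_\h\Phi_p$. So only invariants with $e\neq0$ contribute to either side.

Fix $e\in\Q^\times$, and put $\Phi_e=\otimes_\nu\Phi_{\nu,e}$. At the primes in $S$, we use the descents in the definition of $\cP(V_p)$. At almost all primes, we use the unramified descent of Lemma \ref{descent}. By that lemma, the contributions of $e$ to $\Theta(\Phi)$ and $\Theta(\cF_\h\Phi)$ are
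\begin{equation}\label{two sums}
\sum_{b\in\Q}\Theta^\flat(\Phi_e(\cdot,b))\qquad\text{and}\qquad\sum_{b\in\Q}\Theta^\flat((\cF_\h\Phi_e)(\cdot,b)).
\end{equation}
For every $b\in\A$, we have
$$
\Theta^\flat(\Phi_e(\cdot,b))=\Theta^\flat(\cF_{V^\flat}\Phi_e(\cdot,b))=\Theta^\flat(\cF_{\h^\flat}\cF_{V^\flat}\Phi_e(\cdot,b)).
$$
Indeed, $\Phi_{p,e}(\cdot,b_p)\in\cD(V_p^\flat)$ for $p\in S$. So only separable polynomials occur in the first two sums, and the first equality follows from \eqref{contribution} and Lemma \ref{voronoi}. The second equality is the inductive hypothesis.

The last expression is a Schwartz--Bruhat function of $b\in\A$, since $\Theta^\flat$ is tempered. By \eqref{factor} and the product formula for Weil indices, its Fourier transform is $b\mapsto\Theta^\flat((\cF_\h\Phi_e)(\cdot,b))$. The Poisson summation formula shows that the two sums in \eqref{two sums} are equal.
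\end{proof}

\subsection{Base change away from $S$}\label{weak}

\begin{thm}\label{weak thm}
For each $n$ there is a $d$ such that every number field of degree at most $n$ is $d$-good.
\end{thm}

\begin{proof}
We use induction on $n$ and, for fixed $n$, on the number $r$ of complex places. The case $r=0$ is Proposition \ref{real}. Let $E$ have degree $n$ and $r\geq1$ complex places. By induction, there is a $d$ such that all fields of smaller degree, and all fields of degree $n$ with fewer complex places, are $d$-good. Let $c$ be attached to $n$ and $d$ by Lemma \ref{voronoi}.

For each $p\in S$, choose $\Phi_p$ and $z_p\in E_p$ as in Proposition \ref{test}. We make these choices depend only on the isomorphism class of $E_p$. Put
$$
\kappa_S=\otimes_{p\in S}\,\kappa(\cF_\h\Phi_p,z_p)\neq0 .
$$
As $E$ varies, there are only finitely many possibilities for $\kappa_S$. So it suffices to verify the hypothesis of Lemma \ref{converse}. We use the space $V_\infty$ of \S\ref{infinity}, with $\cA=E_\infty=E\otimes\R$.

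\smallskip
\emph{Step 1: a Voronoi formula over $E$.}
Let $\Phi_\infty\in\cC$, and let $\Phi_p$ be arbitrary for $p\notin S$. Every polynomial which contributes to $\Theta(\Phi)$ or $\Theta(\cF_V\Phi)$ is separable, and it has fewer than $r$ pairs of non-real roots. So it defines a product of $d$-good fields. Since $\Phi_p\in\cD(V_p)$ for $p\in S$, Lemma \ref{voronoi} and \eqref{contribution} give $\Theta(\cF_V\Phi)=\Theta(\Phi)$. Theorem \ref{poisson} applies to both $\Phi$ and $\cF_V\Phi$. Therefore
\begin{equation}\label{key}
\Theta(\cF_V\cF_\h\Phi)=\Theta(\cF_\h\cF_V\Phi)=\Theta(\cF_V\Phi)=\Theta(\Phi)=\Theta(\cF_\h\Phi).
\end{equation}

Let $z$ be a generator of $E$ which is close to $z_p$ for all $p\in S$, and let $P$ be its characteristic polynomial. Fix a prime $\ell\notin S$. Since $\Phi_\ell$ is arbitrary, we may multiply $\cF_\h\Phi_\ell$ by the characteristic function of the set where $\det(\lambda-X)\equiv P\pmod{\ell^m}$. This operation commutes with $\cF_V$. It replaces the two outer terms of \eqref{key} by subseries of absolutely convergent series. As $m\to\infty$, only the terms with characteristic polynomial $P$ remain. By \eqref{contribution} and Lemma \ref{kirillov}, we obtain
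\begin{equation}\label{voronoi E}
D_E\big(\kappa(\cF_\h\Phi_\infty,z)\otimes\kappa_S\otimes\kappa'\big)=0
\end{equation}
for every vector $\kappa'$ in the component of $\sigma_E$ at the finite places outside $S$.

Let $\cK$ be the closed subspace of all $\kappa\in\sigma_{E_\infty}$ such that $D_E(\kappa\otimes\kappa_S\otimes\kappa')=0$ for every $\kappa'$. It is stable under $\bt(a)$ for each $a\in E^\times$ which is close to $1$ above $S$. By weak approximation, it is stable under $\bt(E_\infty^\times)$. By \eqref{voronoi E}, weak approximation and continuity in $z$, it contains $\kappa(\cF_\h\Phi_\infty,z)$ for every generator $z$ of $E_\infty$. Thus Proposition \ref{arch} applies.

\smallskip
\emph{Step 2: invariance of the singular terms.}
Let $u_0$ be the complex place of $E$ singled out in \S\ref{infinity}. From now on, $\kappa'$ denotes a vector in the component of $\sigma_E$ away from $u_0$ and $S$. For $\phi\in I$, put
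$$
D(\phi,\kappa')=D_E(j\phi\otimes\kappa_S\otimes\kappa').
$$
By Proposition \ref{arch}, we have $D=D_0+D_\infty$, where $D_0$ and $D_\infty$ are supported at $0$ and $\infty$ as distributions in $\phi$.

For $\gamma\in\GL_2(E)$, the functional $\Lambda_E\circ\gamma$ depends only on the point $\zeta=B\gamma\in\PP^1(E)$. Denote it by $\Lambda_\zeta$, so that $D_E=\Lambda_\infty-\Lambda_0$. If $\gamma$ fixes $\kappa_S$, then $D\circ\gamma=\Lambda_{B\gamma}-\Lambda_{B\w\gamma}$ is supported at the two points $B\gamma$ and $B\w\gamma$. Let $b,b'\in E^\times$ be sufficiently small above $S$. We apply this to
$$
\gamma=\bn(b),\qquad\gamma=\bn^-(b'),\qquad\gamma=\begin{pmatrix}1&b\\b'&1\end{pmatrix}.
$$
It follows that each of the four differences in the identity
$$
(\Lambda_\infty-\Lambda_0)-(\Lambda_\infty-\Lambda_b)+(\Lambda_{1/b'}-\Lambda_b)-(\Lambda_{1/b'}-\Lambda_0)=0
$$
is supported at the two points in its subscripts. The points $\infty$, $0$, $b$ and $1/b'$ are distinct. Comparing the germs at $\infty$ and at $0$, we obtain
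\begin{equation}\label{germs}
D_\infty\circ\bn(b)=D_\infty,\qquad D_0\circ\bn^-(b')=D_0 .
\end{equation}

\smallskip
\emph{Step 3: vanishing of the singular terms.}
Let $\A_E^S$ be the ring of adeles of $E$ away from $S$. Fix $\phi$ and $\kappa'$, and consider the continuous function
$$
\Xi(b)=D_\infty\big(\bn(b)(\phi,\kappa')\big),\qquad b\in\A_E^S .
$$
Let $\mathfrak L$ be the group of elements of $E$ which lie in a fixed small compact open subgroup above $S$. It is a cocompact lattice in $\A_E^S$. By \eqref{germs}, $\Xi$ is periodic under $\mathfrak L$, so it is bounded.

Fix the components of $b$ away from $u_0$. Then $D_\infty$ factors through a finite jet of $\phi$ at $\infty$, and $\bn(\C)$ acts unipotently on such jets. So $\Xi$ is a polynomial function of $b_{u_0}$. Being bounded, it is independent of $b_{u_0}$. By strong approximation, $\mathfrak L+E_{u_0}$ is dense in $\A_E^S$. Hence $\Xi$ is constant, that is, $D_\infty$ is invariant under $\bn(\A_E^S)$. In the same way, $D_0$ is invariant under $\bn^-(\A_E^S)$.

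Let $q\notin S$ be any prime. Let $\kappa_q\in\sigma_{E_q}$ be the function which is supported on the units and is given there by a character that is non-trivial on each factor. Both $\kappa_q$ and $\w\kappa_q$ have compact support. So the averages of $\kappa_q$ over large compact subgroups of $\bn(E_q)$ and of $\bn^-(E_q)$ vanish. Therefore $D_\infty$ and $D_0$ vanish whenever the component of $\kappa'$ at $q$ is $\kappa_q$. Since $j$ is surjective, the hypothesis of Lemma \ref{converse} is satisfied. This completes the induction.
\end{proof}

\subsection{The places above $S$}
Theorem \ref{weak thm} gives a representation $\Pi_E$ for every number field $E$, with the correct local components away from $S$. We identify the remaining components using Brauer induction and the local converse theorem. Twisting by highly ramified characters to isolate one place is a method of Deligne (\cite{Del73}).

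\begin{prop}\label{strong}
For every place $u$ of $E$ above $p\in S$, we have $\Pi_{E,u}\cong\BC_u(\pi_p)$.
\end{prop}

\begin{proof}
Let $\varphi_u$ and $\varphi_u^0$ be the parameters of $\Pi_{E,u}$ and $\BC_u(\pi_p)$. They have the same determinant. For a virtual Artin representation $\tau$ of $\mathrm{Gal}(\overline E/E)$, put
$$
\varrho_p(E,\tau)=\prod_{u\mid p}\frac{\gamma(s,\varphi_u\otimes\tau_u,\psi\circ\tr)}{\gamma(s,\varphi^0_u\otimes\tau_u,\psi\circ\tr)} .
$$
If $\tau_u$ is a sufficiently ramified character, then the factor at $u$ is $1$. We shall use repeatedly that finitely many local characters of finite order are the components of a Hecke character of finite order.

Suppose that $\sum_in_i\Ind_{E_i}^\Q\chi_i=0$, where the $\chi_i$ are characters of finite order. Consider the functional equation of $\prod_iL(s,\Pi_{E_i}\otimes\chi_i)^{n_i}$. By the inductivity of local factors and the product formula for the $\lambda$-constants (\cite{Del73}), it reduces to
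$$\prod_{p'\in S}\prod_i\varrho_{p'}(E_i,\chi_i)^{n_i}=1.$$
Twist the relation by a Hecke character of $\Q$ of finite order which is trivial at $p$ and highly ramified at the other primes in $S$. We find that $\prod_i\varrho_p(E_i,\chi_i)^{n_i}=1$. By Brauer's theorem, there is therefore a homomorphism $\varrho$ on the group of virtual Artin representations of $\Q$ such that
$$\varrho(\Ind_E^\Q\chi)=\varrho_p(E,\chi)$$
for all fields $E$ and all characters $\chi$ of finite order.

We claim that $\varrho(\Ind_E^\Q\tau)=\varrho_p(E,\tau)$ whenever $\tau$ factors through a nilpotent group. Indeed, such a $\tau$ is a combination of representations induced from characters of fields $E'$ which are obtained from $E$ by a tower of cyclic extensions of prime degree. By strong multiplicity one, $\Pi_{E'}$ is the iterated base change of $\Pi_E$ in the sense of \cite{Lan80}. This base change is compatible with restriction of parameters at every place. The claim follows from inductivity, since the $\lambda$-constants cancel in the quotient.

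Next, let $\tau$ be a virtual Artin representation of $\Q$ whose restriction to a decomposition group at $p$ is zero. Let $\mathcal G$ be a finite Galois group through which it factors. By Brauer's theorem, $1=\sum_in_i\Ind_{H_i}^{\mathcal G}\chi_i$ with each $H_i$ nilpotent. Then $\tau=\sum_in_i\Ind_{H_i}^{\mathcal G}(\chi_i\otimes\tau|_{H_i})$. Each $\chi_i\otimes\tau|_{H_i}$ is zero on every decomposition group above $p$. So the claim gives $\varrho(\tau)=1$.

Now let $E$ and $\chi$ be arbitrary. For each $u\mid p$, Krasner's lemma gives a totally real field $E^{(u)}$ with $E^{(u)}\otimes\Q_p\cong E_u$. Choose a Hecke character $\chi^{(u)}$ of $E^{(u)}$, of finite order, whose component at $p$ is $\chi_u$. The virtual representation
$$\Ind_E^\Q\chi-\sum_{u\mid p}\Ind_{E^{(u)}}^\Q\chi^{(u)}$$
is zero on a decomposition group at $p$. Hence, by Proposition \ref{real},
$$
\varrho_p(E,\chi)=\prod_{u\mid p}\varrho_p(E^{(u)},\chi^{(u)})=1 .
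$$

Finally, fix $u$. Take $\chi_u$ to be an arbitrary character of finite order, and take $\chi$ to be highly ramified at the other places above $p$. We find that $\Pi_{E,u}$ and $\BC_u(\pi_p)$ have the same $\gamma$-factors after twisting by $\chi_u$. Every quasi-character of $E_u^\times$ is an unramified twist of a character of finite order. Both representations are generic, and they have the same central character. By the local converse theorem for $\GL_2$ (\cite[Corollary 2.19]{JL70}), they are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Theorem \ref{weak thm} and Proposition \ref{strong}. Suppose that $k\geq2$ and that $\Pi_E$ is induced from two Hecke characters. The Archimedean components of $\Pi_E$ show that these characters become algebraic after twisting by $|\cdot|^{N/2}$. By the Chebotarev density theorem, the $\ell$-adic representation of $f$ then becomes reducible over $E$. So $f$ has complex multiplication (\cite{Rib77}).
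\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{BCDT01}, $A$ corresponds to a newform of weight $2$. Theorem \ref{main} gives
$$L(s,A/E,\chi)=L(s-\tfrac12,\Pi_E\otimes\chi)$$
for every number field $E$ and every Hecke character $\chi$ of finite order. This function is entire. Indeed, either $\Pi_E$ is cuspidal, or it is induced from two characters which are non-trivial on the unit circle at the complex places. This proves (1), and it proves (2) for monomial $\tau$. The general case of (2) follows from Brauer's theorem.
\end{proof}

\end{document}
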